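\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Finite depth and amenability of Hadamard subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that a complex Hadamard matrix whose spin model subfactor has
finite depth is equivalent to a matrix of roots of unity. An exponent for
these roots can be read from the principal graph. For a matrix of prime
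order $p$ they are $p$th roots of unity. Hence the Fourier matrix is the
only finite depth example of prime order $p\le17$, and the only circulant
one of any prime order. Any other example of prime order would produce a
non-Desarguesian projective plane of that order.

We also find an arithmetic obstruction to amenability: if the subfactor
is amenable, then a normalized determinant of the matrix is a root of
unity. It follows that every member of Petrescu's family of order seven,
without exception, gives a nonamenable subfactor. The proofs compute
determinants of the connection on the simple summands of the higher
relative commutants.
\end{abstract}
\maketitle

\section{Introduction}
Let $H\in M_q(\C)$ be a Hadamard matrix, so that $|H_{ab}|=1$ for all
$a,b$ and $HH^*=qI_q$. Permuting the rows or columns, or multiplying them
by phases, gives an equivalent matrix. Each equivalence class contains a
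\emph{dephased} matrix, one whose first row and column consist of ones.
We write $\mathrm{BH}(q,k)$ for the Hadamard matrices of order $q$ with
entries in the group $\mu_k$ of $k$th roots of unity. These are called
Butson matrices. The basic example is the Fourier matrix
$F_q\in\mathrm{BH}(q,q)$.

Hadamard matrices entered operator algebras through Popa's work on
orthogonal maximal abelian subalgebras \cite{P83}. If $D$ is the diagonal
algebra and $U=q^{-1/2}H$, then
\[
\begin{matrix}
UDU^*&\subset&M_q(\C)\\
\cup&&\cup\\
\C&\subset&D
\end{matrix}
\]
is a commuting square. Iterating the basic construction yields an
irreducible hyperfinite subfactor $N\subset M$ of index $q$, the
\emph{Hadamard subfactor} of $H$ \cite{N10}. Let
$N\subset M=M_0\subset M_1\subset\cdots$ be its Jones tower, put
$P_n=N'\cap M_{n-1}$, and let $\Gamma$ be the principal graph. The
subfactor has \emph{finite depth} if $\Gamma$ is finite, and it is
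\emph{amenable} if $\|\Gamma\|^2=q$. Finite depth implies amenability.
Amenable hyperfinite subfactors are the ones covered by Popa's
classification theory \cite{P94}.

Determining the standard invariant from $H$ is an old problem
\cite[Section~2.11]{J21}. At one extreme the invariant is
Temperley--Lieb. Bisch and Nicoara \cite{BN1} proved that this happens for
Petrescu's sixth-root matrix of order seven, for all but countably many
members of his one-parameter family \cite{Pet97}, and for several other
classes. This paper concerns the other extreme. The Fourier matrices give
subfactors of depth two, and twisted tensor products of Fourier matrices
give further finite depth examples in composite orders \cite{Bu15}.
Montgomery found criteria for infinite depth based on the angle operator
(see the references in \cite{BN1,BN2}). The strongest general restriction
known to us is due to Bisch and Nicoara: finite depth forces the entries
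of a dephased matrix to be algebraic \cite[Corollary~4.1]{BN2}. We show
that they are roots of unity.

\begin{theorem}\label{thm:roots}
Let $H$ be a dephased Hadamard matrix of order $q\ge2$ whose subfactor has
finite depth. Let $A$ be the adjacency matrix of the principal graph, and
let $m\in\Z$ be the product of the distinct nonzero eigenvalues of $A^2$.
Then $H\in\mathrm{BH}(q,m)$.
\end{theorem}

For $H=F_q$ one has $m=q$, so the exponent cannot be lowered in general.
In prime order we can say much more.

\begin{theorem}\label{thm:prime}
Let $H$ be a dephased Hadamard matrix of prime order $p$. Suppose that its
subfactor has finite depth or, more generally, that it is amenable and $H$
is a Butson matrix. Then $H\in\mathrm{BH}(p,p)$. Moreover $H$ is
equivalent to $F_p$ in each of the following cases.
\begin{enumerate}
\item $p\le17$.
\item $H$ is equivalent to a circulant matrix.
\item Every projective plane of order $p$ is Desarguesian.
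\end{enumerate}
\end{theorem}

Thus each prime order has only finitely many finite depth examples,
although it may have a continuum of Hadamard matrices. In orders $7$,
$11$, $13$ and $17$ the finite depth examples are now completely known,
even though the Hadamard matrices of these orders have not been
classified.

Our third result needs no finiteness assumption. Put
\begin{equation}\label{eq:kappa}
\kappa(H)=\frac{(\det H)^{2q}}{q^{q^2}\prod_{a,b}H_{ab}^2}.
\end{equation}
This number has modulus one and depends only on the equivalence class
of $H$.

\begin{theorem}\label{thm:amenable}
If the subfactor of $H$ is amenable, then $\kappa(H)$ is a root of unity.
\end{theorem}

The theorem shows that every member of Petrescu's family is nonamenable,
including the parameters not covered in \cite{BN1}. The same holds for all
436 classes in $\mathrm{BH}(13,6)$, whose higher relative commutants were
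left open there.

Here is an outline of the proofs. A cross-ratio of four entries of $H$ is
the first term of a sequence of unitaries $Z_0,Z_1,\ldots$, where $Z_r$
commutes with $P_{2r+1}$. All the later terms have determinant one. On
the other hand, $\det Z_r$ is a product over the vertices of $\Gamma$,
with exponents counting paths of length $2r+1$. For a finite graph the
path counts satisfy a linear recurrence which can be run backwards. This
gives Theorem~\ref{thm:roots} in Section~\ref{sec:depth}.

For Theorem~\ref{thm:amenable} we choose an absolute value for which
$\kappa(H)$ is not a unit. Logarithms of determinants then define a
function on the fusion graph with constant nonzero drift. In
Section~\ref{sec:norm} we use a semi-invariant of the Clebsch--Gordan maps
to show that its increments are bounded, and this forces
$\|\Gamma\|^2<q$. In Section~\ref{sec:prime} we combine the two theorems
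with a computation in a local group ring. Section~\ref{sec:families}
treats examples and families.

Taking determinants of a categorical identity to produce roots of unity
is the method of Vafa and of Anderson and Moore \cite{V88,AM88}. Etingof
developed it for tensor categories \cite{E02}. The finite depth case of
Theorem~\ref{thm:amenable} also follows from \cite[Theorem~1.2]{BN2},
where the unitary $W$ of Section~\ref{sec:quotients} is shown to have
finite order.

We state plainly what is not proved. We compute no standard invariant of
infinite depth, so we do not decide whether all of Petrescu's subfactors
are Temperley--Lieb. For $p>17$ the passage from $\mathrm{BH}(p,p)$ to the
Fourier matrix is conditional unless $H$ is circulant.

\section{Coordinates for the relative commutants}\label{sec:coordinates}
Let $X$ be the index set of $H$. We write $(\epsilon_a)_{a\in X}$ for the
standard basis of $\C^q$, $E_{ab}$ for the matrix units,
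$\one=\sum_a\epsilon_a$, and $J$ for the all-ones matrix.

\subsection{The odd relative commutants}
For $r\ge0$ let $U_r$ be the unitary on $(\C^q)^{\otimes(r+1)}$ with entries
\[
(U_r)_{(a_0,\ldots,a_r),(y_0,\ldots,y_r)}
=q^{-(r+1)/2}\prod_{j=0}^rH_{a_jy_j}
 \prod_{j=0}^{r-1}\overline{H_{a_{j+1}y_j}}.
\]
Ocneanu compactness gives
\begin{equation}\label{eq:compact}
P_{2r+1}=\bigl(D\otimes M_q(\C)^{\otimes r}\bigr)\cap
U_r\bigl(M_q(\C)^{\otimes r}\otimes D\bigr)U_r^*,
\end{equation}
see \cite[Propositions~2.2--2.4]{N10} and \cite[Section~3]{BN1}, where
$U_r$ is denoted by $U_{2r}$. In these coordinates the inclusion
$P_{2r+1}\subset P_{2r+3}$ is $x\mapsto x\otimes1$. The Jones projection
$e_{2r+2}\in P_{2r+3}$ is $1\otimes q^{-1}J$.

We recall how the principal graph describes these algebras
\cite[Chapter~4]{GHJ}. Let $A$ be its adjacency matrix and $*$ its root,
and put
\[
m_r(Y)=(A^{2r+1})_{Y,*}.
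\]
The simple summands of $P_{2r+1}$ are indexed by the vertices $Y$ with
$m_r(Y)>0$, and the summand $Y$ is a matrix algebra of size $m_r(Y)$. If
$f$ is a minimal projection in that summand, then $fe_{2r+2}$ is a minimal
projection in the summand $Y$ of $P_{2r+3}$.

For $a,b\in X$ let $V_r(a,b)$ be $\sqrt q$ times the block of $U_r$ in
which $a_0=a$ and $y_r=b$. This is an operator on $(\C^q)^{\otimes r}$,
and $V_0(a,b)$ is the scalar $H_{ab}$. By \eqref{eq:compact}, each
$x\in P_{2r+1}$ can be written as
\[
x=\sum_aE_{aa}\otimes x_a,\qquad U_r^*xU_r=\sum_bx'_b\otimes E_{bb}.
\]
Comparing blocks gives
\begin{equation}\label{eq:flat}
x_aV_r(a,b)=V_r(a,b)x'_b\qquad(a,b\in X).
\end{equation}

\begin{lemma}\label{lem:blocks}
Each $V_r(a,b)$ is unitary, and
\begin{equation}\label{eq:jones}
V_{r+1}(a,b)(\eta\otimes\epsilon_b)=V_r(a,b)\eta\otimes q^{-1/2}\one
\qquad\bigl(\eta\in(\C^q)^{\otimes r}\bigr).
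\end{equation}
For $r\ge1$ the determinant of $V_r(a,b)$ is a function of $a$ times a
function of $b$.
\end{lemma}
\begin{proof}
Put $\theta_{cb}=q^{-1/2}(\overline{H_{sc}}H_{sb})_{s\in X}$. Separating
the last two factors in the definition of $U_{r+1}$ gives
\[
V_{r+1}(a,b)(\eta\otimes\epsilon_c)=V_r(a,c)\eta\otimes\theta_{cb}.
\]
The case $c=b$ is \eqref{eq:jones}. For fixed $b$ the vectors
$\theta_{cb}$ are orthonormal, so $O_b\epsilon_c=\theta_{cb}$ defines a
unitary. Hence
\[
V_{r+1}(a,b)=(1\otimes O_b)\sum_cV_r(a,c)\otimes E_{cc}.
\]
Unitarity follows by induction. The first factor depends only on $b$ and
the second only on $a$, which proves the last assertion.
\end{proof}

\subsection{The row-quotient projections}\label{sec:quotients}
Let $Q_{ab}$ be the projection onto the unit vector
$q^{-1/2}(\overline{H_{ay}}H_{by})_{y\in X}$. The block matrix $W=(Q_{ab})$
is a unitary on $\C^q\otimes\C^q$ \cite{BaN07}. Let $W_n$ be the unitary on
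$(\C^q)^{\otimes n}\otimes\C^q$ with blocks
\begin{equation}\label{eq:Wn}
(W_n)_{\mathbf a,\mathbf b}=Q_{a_1b_1}\cdots Q_{a_nb_n}.
\end{equation}
The space $P_n$ is isomorphic to the fixed space of the normalized partial
trace of $W_n$ over its last leg
\cite[Proposition~3.2 and Section~4.2]{BN1}. This partial trace is an
average of compressions of a unitary. Therefore
\begin{equation}\label{eq:fixed}
\dim P_n=\dim\{f\in(\C^q)^{\otimes n}:
W_n(f\otimes\xi)=f\otimes\xi\text{ for all }\xi\}.
\end{equation}

\begin{lemma}\label{lem:detW}
One has $\det W=\pm\kappa(H)$.
\end{lemma}
\begin{proof}
The entry of $W$ in position $((a,y),(b,z))$ is
$q^{-1}\overline{H_{ay}}\,H_{az}H_{by}\,\overline{H_{bz}}$. Thus
$W=q^{-1}\Delta(H\otimes H^{\mathsf T})\Sigma\Delta$, where $\Sigma$ is the
flip and $\Delta$ is diagonal with entries $\overline{H_{ay}}$. Now take
determinants.
\end{proof}

\section{Subfactors of finite depth}\label{sec:depth}
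Fix $a,a',b,b'\in X$ and put
\[
Z_r=V_r(a,b)\,V_r(a',b)^{-1}\,V_r(a',b')\,V_r(a,b')^{-1}.
\]
By Lemma~\ref{lem:blocks},
\begin{equation}\label{eq:detZ}
Z_0=\frac{H_{ab}H_{a'b'}}{H_{a'b}H_{ab'}},\qquad
\det Z_r=1\quad(r\ge1).
\end{equation}

\begin{lemma}\label{lem:factor}
There are phases $\zeta_Y$, indexed by the odd vertices of $\Gamma$, such
that
\[
\det Z_r=\prod_Y\zeta_Y^{\,m_r(Y)}\qquad\text{for all }r\ge0.
\]
\end{lemma}
\begin{proof}
Four applications of \eqref{eq:flat} show that $Z_r$ commutes with $x_a$
for every $x\in P_{2r+1}$. The map $x\mapsto x_a$ is a unital
$*$-homomorphism. For a projection $f\in P_{2r+1}$ let $\zeta(f)$ be the
determinant of $Z_r$ on the range of $f_a$. This function is multiplicative
on orthogonal sums. It takes the same value on equivalent projections,
since $Z_r$ commutes with the partial isometry joining their ranges.

By \eqref{eq:jones}, and the same identity for the inverses,
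\[
Z_{r+1}(\xi\otimes\one)=Z_r\xi\otimes\one.
\]
The range of $(fe_{2r+2})_a$ is the range of $f_a$ tensored with $\one$.
Hence $\zeta(fe_{2r+2})=\zeta(f)$. The value of $\zeta$ on a minimal
projection of the summand $Y$ is therefore a phase $\zeta_Y$ independent
of $r$. The identity of $P_{2r+1}$ is an orthogonal sum containing $m_r(Y)$
such projections for each $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Let $g(t)=\sum_rc_rt^r$ be the monic polynomial whose roots are the
distinct nonzero eigenvalues of $A^2$. These are algebraic integers and
are permuted by Galois conjugation, so $g\in\Z[t]$ and $c_0=\pm m$. Since
$A$ is symmetric, it is diagonalizable and $g(A^2)A=0$. Thus
\[
\sum_rc_r\,m_r(Y)=0\qquad\text{for every }Y.
\]
Lemma~\ref{lem:factor} gives $\prod_r(\det Z_r)^{c_r}=1$. By
\eqref{eq:detZ} this reads $Z_0^{\,m}=1$. If $a'$ is the first row and $b'$
the first column, then $Z_0=H_{ab}$.
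\end{proof}

\section{The norm of the principal graph}\label{sec:norm}
\subsection{Absolute values}
We use absolute values $|\cdot|_v$ on $\C$ of two kinds. They are either
nonarchimedean or of the form $|\sigma(\cdot)|$ for a field automorphism
$\sigma$ of $\C$. If $\kappa\in\C^\times$ is not a root of unity, then
$|\kappa|_v\ne1$ for one of them. For algebraic $\kappa$ this follows from
Kronecker's theorem, since absolute values on a number field extend to
$\C$. A transcendental $\kappa$ is sent to $2\kappa$ by an automorphism.

For a matrix $B$, let $\|B\|_v$ be the largest absolute value of an entry
in the first case, and the operator norm of $\sigma(B)$ in the second. This
norm is subadditive and submultiplicative. It is multiplicative on tensor
products and does not increase on passing to a block. For a square matrix
of size $n$ one has $|\det B|_v\le\|B\|_v^n$.

The next assertion is not restricted to Hadamard matrices.

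\begin{proposition}\label{prop:growth}
Let $W=(Q_{ab})\in M_q(\C)\otimes M_d(\C)$ be a unitary with self-adjoint
blocks $Q_{ab}\in M_d(\C)$. Define $W_n$ by \eqref{eq:Wn}, and let $b_n$ be
the dimension on the right of \eqref{eq:fixed}. Put
\[
c=\frac{\log|\det W|_v}{qd},\qquad L=\log\|W^{-1}\|_v.
\]
If $c\ne0$, then $L\ge|c|$ and
\[
b_n\le\bigl(q\,e^{-c^2/(2L^2)}\bigr)^n\qquad(n\ge0).
\]
\end{proposition}

\subsection{A function with constant drift}
Call $T:(\C^q)^{\otimes k}\to(\C^q)^{\otimes l}$ an \emph{intertwiner} if
$(T\otimes1)W_k=W_l(T\otimes1)$. Intertwiners are closed under composition,
adjoints and tensor products. Since $\sum_bQ_{ab}Q_{cb}=\delta_{ac}I$, the
vector $R=\sum_a\epsilon_a\otimes\epsilon_a$ is an intertwiner. We obtain a
rigid $C^*$-tensor category in which $\C^q$ is self-dual.

Its objects are the ranges $Y\subset(\C^q)^{\otimes n}$ of intertwining
projections. Write $d_Y=\dim Y$, and let $W_Y$ be the restriction of $W_n$
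to $Y\otimes\C^d$. With the evident placement of legs,
\begin{equation}\label{eq:product}
W_{\C^q\otimes Y}=W\,W_Y.
\end{equation}
For irreducible $Y$ and $Z$, let $\Lambda_{YZ}$ be the multiplicity of $Z$
in $\C^q\otimes Y$. Then $\Lambda$ is symmetric by Frobenius reciprocity,
and $b_n=(\Lambda^n)_{11}$, where $1$ denotes the trivial object. The numbers
\[
p(Y,Z)=\frac{\Lambda_{YZ}\,d_Z}{q\,d_Y}
\]
are transition probabilities. Define
\[
h(Y)=\frac{\log|\det W_Y|_v}{d\,d_Y}.
\]
This depends only on the isomorphism class of $Y$.

\begin{lemma}\label{lem:drift}
For every irreducible $Y$ one has $\sum_Zp(Y,Z)\bigl(h(Z)-h(Y)\bigr)=c$.
\end{lemma}
\begin{proof}
Computing the determinant of each side of \eqref{eq:product} gives
\[
\prod_Z(\det W_Z)^{\Lambda_{YZ}}=(\det W)^{d_Y}(\det W_Y)^q.
\]
Take logarithms of absolute values and divide by $qdd_Y$.
\end{proof}

\subsection{Bounded increments}
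We use the following characterization of full noncommutative rank
\cite[Theorem~1.4]{GGOW}. Let $B_1,\ldots,B_t$ be square complex matrices
of the same size, and suppose that
$\dim\sum_iB_i\mathcal U\ge\dim\mathcal U$ for every subspace $\mathcal U$.
Then $\sum_iB_i\otimes C_i$ is invertible for some square matrices $C_i$.

The hypothesis holds if $\sum B_i^*B_i=\sum B_iB_i^*=\lambda I$ with
$\lambda>0$. Indeed, let $f$ and $f'$ be the projections onto $\mathcal U$
and $\sum_iB_i\mathcal U$. Then
\[
\lambda\Tr f=\sum_i\Tr(f'B_ifB_i^*)\le\sum_i\Tr(f'B_iB_i^*)=\lambda\Tr f'.
\]

\begin{lemma}\label{lem:increments}
If $Y$ and $Z$ are irreducible and $\Lambda_{YZ}>0$, then
$|h(Y)-h(Z)|\le L$.
\end{lemma}
\begin{proof}
Choose an isometric intertwiner
$T=\sum_a\epsilon_a\otimes T_a:Z\to\C^q\otimes Y$. Then
$\sum_aT_a^*T_a=I$. Also
\[
\sum_aT_aT_a^*=(R^*\otimes1)(1\otimes TT^*)(R\otimes1)
\]
is an intertwiner of $Y$, hence equals $(d_Z/d_Y)I$. Let $E_{\alpha\beta}$
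run through the matrix units from $\C^{d_Y}$ to $\C^{d_Z}$. The square
matrices $T_a\otimes E_{\alpha\beta}$ satisfy the condition above with
$\lambda=d_Z$. So there are an integer $s\ge1$ and maps
$A_a:\C^{sd_Y}\to\C^{sd_Z}$ for which
\[
F=\sum_aT_a\otimes A_a
\]
is invertible. Fix bases of $Y$ and $Z$, and let $\ell=sd_Yd_Z$ be the size
of $F$.

For $k\ge1$ let $W_Y^{[k]}$ be the product of $k$ copies of $W_Y$ on
$Y\otimes(\C^d)^{\otimes k}$, the $j$th copy acting on $Y$ and on the $j$th
factor $\C^d$. Define $W_Z^{[k]}$ and $W^{[k]}$ in the same way. Then
\begin{equation}\label{eq:detk}
\log|\det W_Y^{[k]}|_v=kd^kd_Y\,h(Y),
\end{equation}
and likewise for $Z$. Copies of $W$ and $W_Y$ commute when they act on
different factors $\C^d$. Therefore \eqref{eq:product} gives
\[
W^{[k]}W_Y^{[k]}(T\otimes1)=(T\otimes1)W_Z^{[k]}.
\]
Let $B_{ab}$ be the blocks of $(W^{[k]})^{-1}$. The last identity says that
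\[
T'_a:=W_Y^{[k]}(T_a\otimes1)(W_Z^{[k]})^{-1}=\sum_bT_b\otimes B_{ab}.
\]

Consider $F_k=\sum_aT'_a\otimes A_a$, a square matrix of size $\ell d^k$.
The first expression for $T'_a$, together with \eqref{eq:detk}, gives
\[
\log|\det F_k|_v=d^k\log|\det F|_v+\ell d^kk\bigl(h(Y)-h(Z)\bigr).
\]
Since $\|B_{ab}\|_v\le e^{kL}$, the second expression gives
$\|F_k\|_v\le Ce^{kL}$ with $C$ independent of $k$. Hence
\[
\log|\det F_k|_v\le\ell d^k(\log C+kL).
\]
Divide by $\ell d^kk$ and let $k\to\infty$. This yields $h(Y)-h(Z)\le L$.
Since $\Lambda$ is symmetric, we may exchange $Y$ and $Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Under the probabilities $p(Y,\cdot)$, the increment $h(Z)-h(Y)$ has mean
$c$ and lies in $[-L,L]$. In particular $L\ge|c|>0$. By Hoeffding's lemma,
\[
\sum_Zp(Y,Z)e^{-s(h(Z)-h(Y))}\le e^{-sc+s^2L^2/2}\qquad(s\in\mathbb R).
\]
Take $s=c/L^2$ and put $\varphi(Y)=d_Ye^{-sh(Y)}$. Then
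$\Lambda\varphi\le\lambda\varphi$ with $\lambda=qe^{-c^2/(2L^2)}$. As
$\varphi$ is positive,
\[
b_n\varphi(1)\le(\Lambda^n\varphi)(1)\le\lambda^n\varphi(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
Suppose that $\kappa(H)$ is not a root of unity, and choose $v$ with
$|\kappa(H)|_v\ne1$. By Lemma~\ref{lem:detW}, the unitary $W$ of
Section~\ref{sec:quotients} has $c\ne0$. The dimension of $P_n$ is the number
of closed walks of length $2n$ at the root of $\Gamma$, so
$\|\Gamma\|^2=\lim_n(\dim P_n)^{1/n}$. Now \eqref{eq:fixed} and
Proposition~\ref{prop:growth} give
\[
\|\Gamma\|^2\le q\,e^{-c^2/(2L^2)}<q.\qedhere
\]
\end{proof}

For a Butson matrix, Theorem~\ref{thm:amenable} and \eqref{eq:kappa} show
that amenability implies
\begin{equation}\label{eq:balance}
2\,v(\det H)=q\,v(q)
\end{equation}
for every additive nonarchimedean valuation $v$ on a number field
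containing the entries.

\section{Matrices of prime order}\label{sec:prime}
Let $p$ be an odd prime and let $H$ be a dephased Butson matrix of order
$p$. Its entries lie in $\mu_{m'}\mu_{p^k}$ for some $k\ge1$ and some $m'$
prime to $p$. Write
\[
H_{ay}=\alpha_{ay}\beta_{ay},\qquad
\alpha_{ay}\in\mu_{m'},\quad\beta_{ay}\in\mu_{p^k}.
\]
Both $(\alpha_{ay})$ and $(\beta_{ay})$ have ones in the first row and column.

\subsection{Two kinds of row pairs}
The first lemma rests on the classical description of vanishing sums of
roots of unity, for which see \cite{LL00}.

\begin{lemma}\label{lem:types}
For two distinct rows $a,b$, one of the following holds.
\begin{enumerate}
\item[(I)] For every $\beta\in\mu_{p^k}$, the sum of
$\alpha_{ay}/\alpha_{by}$ over the columns $y$ with
$\beta_{ay}/\beta_{by}=\beta$ is zero.
\item[(II)] One has $\alpha_{ay}=\alpha_{by}$ for all $y$, and
$\beta_{ay}/\beta_{by}$ runs once through $\mu_p$.
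\end{enumerate}
Moreover, either all pairs are of kind \textup{(I)} or all pairs are of kind
\textup{(II)}.
\end{lemma}
\begin{proof}
Let $c(\beta)\in\Q(\mu_{m'})$ be the sum in (I). Orthogonality gives
$\sum_\beta c(\beta)\beta=0$. The cyclotomic polynomial
$\sum_{j<p}t^{jp^{k-1}}$ is irreducible over $\Q(\mu_{m'})$. Hence $c$ is
constant on each coset of $\mu_p$.

If $c$ is nonzero on some coset, then each element of that coset occurs as
a ratio $\beta_{ay}/\beta_{by}$. There are only $p$ columns, so each occurs
exactly once. Consequently $\alpha_{ay}/\alpha_{by}$ is constant in $y$.
The first column shows that this constant is one and that the coset is
$\mu_p$. This is (II).

It follows that any two rows of $(\alpha_{ay})$ are orthogonal or equal,
according as the pair is of kind (I) or (II). The same argument applies to
the columns. If $t$ is the rank of $(\alpha_{ay})$, there are thus exactly
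$t$ distinct rows and $t$ distinct columns. Let $G$ be the $t\times t$ matrix
obtained by deleting repetitions, and let $n_1,\ldots,n_t$ be the
multiplicities of the columns. Then
\[
G\diag(n_1,\ldots,n_t)G^*=pI_t,\qquad\text{so}\qquad
G^*G=p\diag(n_1,\ldots,n_t)^{-1}.
\]
The diagonal entries give $tn_j=p$. Thus $t=p$ or $t=1$.
\end{proof}

\subsection{The determinant at the prime $p$}
Let $v$ be a valuation on $\Q(\mu_{m'p^k})$ with $v(p)=1$, and let $\OO$ be
its valuation ring in the subfield $\Q(\mu_{m'})$. Since $p\nmid m'$, the
maximal ideal of $\OO$ is $p\OO$.

\begin{lemma}\label{lem:integer}
If all pairs of rows are of kind \textup{(I)}, then $v(\det H)$ is an integer.
\end{lemma}
\begin{proof}
Let $\mathcal R=\OO[\mu_{p^k}]$ be the group ring, with basis elements
$[\beta]$ and augmentation $\varepsilon:\mathcal R\to\OO$. It is a local ring
with maximal ideal $\mathfrak m=\varepsilon^{-1}(p\OO)$. Define matrices over
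$\mathcal R$ by
\[
\mathbf H_{ay}=\alpha_{ay}[\beta_{ay}],\qquad
\mathbf K_{ya}=(\mathbf H_{ay})^{-1}.
\]
Condition (I) says that $\mathbf H\mathbf K=pI$. Thus
$\mathbf K=p\mathbf H^{-1}$ over $\mathcal R[1/p]$.

Invertible row and column operations over $\mathcal R$ bring $\mathbf H$ to
the form $\diag(I_r,\mathbf H_1)$, with the entries of $\mathbf H_1$ in
$\mathfrak m$. The inverse operations bring $\mathbf K$ to
$\diag(pI_r,\mathbf K_1)$, where $\mathbf H_1\mathbf K_1=pI$. Write
$\varepsilon(\mathbf H_1)=pB$ with $B$ over $\OO$. Then
$B\,\varepsilon(\mathbf K_1)=I$, so $\det\mathbf K_1$ is a unit of
$\mathcal R$. Therefore $\det\mathbf H$ is $p^{p-r}$ times a unit.

The homomorphism $[\beta]\mapsto\beta$ sends $\mathbf H$ to $H$. It sends
units of $\mathcal R$ to elements of valuation zero. Hence $v(\det H)=p-r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
The case $p=2$ is trivial, so let $p$ be odd. A finite depth subfactor is
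amenable, and its dephased matrix is Butson by Theorem~\ref{thm:roots}. We
may therefore work under the second hypothesis.

By \eqref{eq:balance}, $v(\det H)=p/2$, which is not an integer.
Lemmas~\ref{lem:types} and~\ref{lem:integer} show that all pairs of rows are
of kind (II). Comparing each row with the first gives
$H\in\mathrm{BH}(p,p)$.

Hirasaka, Kim and Mizoguchi \cite{HKM15} showed, by computer search for the
largest primes, that every matrix in $\mathrm{BH}(p,p)$ is equivalent to
$F_p$ when $p\le17$. It is also shown there that any other matrix in
$\mathrm{BH}(p,p)$ gives a non-Desarguesian projective plane of order $p$.
This proves (1) and (3).

For (2), let $(c_{b-a})$ be a circulant matrix equivalent to $H$. The quotient
of two distinct rows is then a constant times a permutation of $\mu_p$. In
particular the numbers $c_{j+1}/c_j$ run once through a coset $\gamma\mu_p$.
Their product is one and $p$ is odd, so $\gamma^p=1$. Thus
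$c_j=c_0e^{2\pi if(j)/p}$ for some $f:\F_p\to\F_p$. For every $s\ne0$ the map
$j\mapsto f(j+s)-f(j)$ is a permutation. Such a function on a prime field is
a quadratic polynomial, by the theorem of Gluck, Hiramine, and
R\'onyai--Sz\H{o}nyi \cite{G90}. Expanding $f(b-a)$ shows that $H$ is
equivalent to $F_p$.
\end{proof}

\section{Examples and families}\label{sec:families}
\subsection{Butson matrices of odd order}
\begin{corollary}\label{cor:butson}
Let $q$ be odd and let $H\in\mathrm{BH}(q,k)$. Suppose that some prime
$p\nmid k$ occurs in $q$ with odd exponent. Then the subfactor of $H$ is
nonamenable.
\end{corollary}
\begin{proof}
The prime $p$ is unramified in $\Q(\mu_k)$, so a valuation $v$ with $v(p)=1$
takes integer values on this field. The left side of \eqref{eq:balance} is
then even and the right side is odd.
\end{proof}

This applies to all of $\mathrm{BH}(7,6)$, $\mathrm{BH}(13,6)$ and
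$\mathrm{BH}(21,3)$.

\subsection{Petrescu's family}
Put $w=e^{\pi i/3}$. As in \cite[Section~6]{BN1}, the family is
\[
H(z)=\begin{pmatrix}
1&1&1&1&1&1&1\\
1&zw&-zw&w^5&-1&-1&w\\
1&-zw&zw&-1&w^5&-1&w\\
1&w^5&-1&z^{-1}w&-z^{-1}w&w&-1\\
1&-1&w^5&-z^{-1}w&z^{-1}w&w&-1\\
1&-1&-1&w&w&w^4&w^5\\
1&w&w&-1&-1&w^5&w^4
\end{pmatrix},\qquad z\in\T.
\]

\begin{corollary}\label{cor:petrescu}
The subfactor of $H(z)$ is nonamenable for every $z\in\T$.
\end{corollary}
\begin{proof}
Number the rows and columns from zero. The matrix commutes with the
permutation $(1\,2)(3\,4)$. On the subspace fixed by this permutation it does
not depend on $z$. On the orthogonal complement it acts as
\[
\begin{pmatrix}2zw&1+w^5\\1+w^5&2z^{-1}w\end{pmatrix},
\]
whose determinant is constant. The product of all the entries of $H(z)$ is
constant too. Hence $\kappa(H(z))=\kappa(H(1))$.

The matrix $H(1)$ lies in $\mathrm{BH}(7,6)$. At a prime of $\Q(w)$ above
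seven, the valuation of $\kappa(H(1))$ is $14\,v(\det H(1))-49$, which is odd.
Thus $\kappa(H(z))$ is not a root of unity, and Theorem~\ref{thm:amenable}
applies.
\end{proof}

\subsection{Finite depth in arbitrary order}
Call a set of dephased Hadamard matrices a \emph{torsion affine family} if it
is a translate of a subtorus of $\T^{q^2}$ by a point of finite order. The
subtorus may be trivial.

\begin{corollary}\label{cor:affine}
For each $q$, the dephased Hadamard matrices of order $q$ with finite depth
lie in finitely many torsion affine families. If a real-analytic curve of
dephased Hadamard matrices is not contained in such a family, then its finite
depth parameters form a discrete set.
\end{corollary}
\begin{proof}
Let $\mathcal V\subset(\C^\times)^{q^2}$ be the variety of matrices with ones
in the first row and column which satisfy
$\sum_yH_{ay}/H_{by}=q\delta_{ab}$. Its points in $\T^{q^2}$ are the dephased
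Hadamard matrices. By Laurent's theorem \cite{L84}, the points of finite order
of $\mathcal V$ lie in finitely many torsion translates of subtori contained
in $\mathcal V$. The finite depth matrices are points of finite order by
Theorem~\ref{thm:roots}. Intersecting these translates with $\T^{q^2}$ proves
the first assertion. The second follows from the identity theorem for analytic
functions.
\end{proof}

\end{document}
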